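\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\rdD}{\lfloor\Delta\rfloor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{thm}

\title[Extension of differential forms via Stokes' theorem]{Extension of
differential forms on log canonical varieties via Stokes' theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
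  Greb, Kebekus and Kov\'acs proved that reflexive logarithmic forms of degree
  $1$, $n-1$ or $n$ on an $n$-dimensional log canonical pair extend to any log
  resolution, with logarithmic poles over the non-klt locus and no poles
  elsewhere.

  We give a short proof that covers all degrees at once. Apart from resolution
  of singularities, its only substantial step is one integration by parts. It
  uses no Hodge theory, no vanishing theorem and no minimal model program.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main result}

\subsection{Introduction}

Let $\sigma$ be a $p$-form on the smooth part of a normal complex variety $Z$ of
dimension $n$. On a resolution $\pi:\wt Z\to Z$ it becomes a rational form. How
bad can its poles along the exceptional divisors be?

For $p=n$, the poles are bounded by the discrepancies. If $p$ is small compared
with the codimension of the singular set, there are no poles, by work of Ohsawa
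\cite{Ohs81}, van Straten--Steenbrink \cite{vSS85} and Flenner \cite{Fle88};
Graf \cite{Gra19} has given a short proof of a logarithmic version in that
range. For log canonical pairs no condition on the codimension is needed. This
was shown by Greb, Kebekus and Kov\'acs \cite{GKK10} for $p\in\{1,n-1,n\}$, and
by the same authors with Peternell \cite{GKKP11} for all $p$. Kebekus and
Schnell \cite{KS21} then discovered that extension in one degree implies
extension in all lower degrees, whatever the singularities are.

The purpose of this paper is to show that the step from degree $p+1$ to degree
$p$ follows from Stokes' theorem. This gives an elementary proof of the
extension theorem for log canonical pairs.

\subsection{Main result}

We prove the theorem in the following form. The terminology is recalled in
Section~\ref{sec:notation}.

\begin{thm}[Extension theorem]\label{thm:main}
  Let $(Z,\Delta)$ be a log canonical pair, where $Z$ is a normal complex
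  variety of dimension $n$ and $\Delta$ is an effective $\Q$-divisor. Denote its
  non-klt locus by $W$. Given a log resolution $\pi:\wt Z\to Z$, write
  $\wt\Delta_{\lc}$ for the sum of all prime divisors that lie in $\pi^{-1}(W)$.
  Then, for every $0\le p\le n$,
  \begin{equation}\label{eq:main}
    \pi_*\Omega^p_{\wt Z}(\log\wt\Delta_{\lc})=\Omega^{[p]}_Z(\log\rdD).
  \end{equation}
  In particular, the sheaf on the left is reflexive.
\end{thm}

\begin{rem}
  A reduced boundary $\Delta$ is contained in $W$. The main result of Greb,
  Kebekus and Kov\'acs, \cite[Thm.~1.1]{GKK10}, is therefore the case where
  $\Delta$ is reduced and $p\in\{1,n-1,n\}$. The general statement is
  \cite[Thm.~1.5]{GKKP11}. What is new here is the proof.
\end{rem}

The idea is as follows. Suppose that $Z\subseteq\C^N$ is affine and that $\pi$
is projective. Away from a divisor, $\wt Z$ then has a K\"ahler potential
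$\varphi$, which tends to $-\infty$ along that divisor. Integration by parts
bounds a weighted $L^2$-norm of $\sigma$ by weighted $L^2$-norms of the
$(p+1)$-forms $d\sigma$ and $dz_j\wedge\sigma$, and these are under control by
descending induction. The weights $e^{s\varphi}$, for $s>0$, exclude poles of
order two or more. Over the klt locus, the weight $1+e^{s\varphi}$ excludes
poles altogether.

\begin{rem}[Comparison with earlier proofs]
  The proof in \cite{GKK10} passes to index-one covers and treats its three
  degrees separately. For $(n-1)$-forms it lifts vector fields to a functorial
  resolution. For $1$-forms it combines Steenbrink's vanishing theorem, formal
  duality and a Hodge-theoretic lemma of Namikawa with an induction over
  hyperplane sections. The proof in \cite{GKKP11} needs the minimal model
  program and the Du Bois property of log canonical singularities. The one in
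  \cite{KS21} needs the Decomposition Theorem and Saito's mixed Hodge modules,
  and its authors raise the question of an analytic proof. None of these tools
  appears below.
\end{rem}

\begin{rem}[Sources of the argument]
  The idea of testing $\sigma$ through $d\sigma$ and the products
  $dz_j\wedge\sigma$, and of descending from degree $n$ in this way, is due to
  Kebekus and Schnell. Proposition~\ref{prop:step} is a one-step variant of
  their criteria \cite[Thms.~1.1 and 1.2]{KS21}. The estimate by which we prove
  it, Proposition~\ref{prop:hardy}, is of a classical type. Integrating by parts
  against a primitive of the K\"ahler form goes back to Donnelly--Fefferman
  \cite{DF83} and Gromov \cite{Gro91}, and Demailly \cite{Dem02} applied Stokes'
  theorem in a similar way to twisted holomorphic forms on compact manifolds.
  Cutting off by means of a plurisubharmonic function is standard in the
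  extension theory of positive currents, see \cite{Sib85}.
\end{rem}

\subsection{Outline of the paper}

Section~\ref{sec:notation} fixes the terminology and reduces
Theorem~\ref{thm:main} to projective resolutions of affine varieties.
Section~\ref{sec:analysis} constructs the potential and proves the weighted
inequality. The theorem is then proved for $n$-forms in Section~\ref{sec:top},
and for forms of lower degree in Section~\ref{sec:lower}.

\part{TOOLS}

\section{Notation and standard facts}\label{sec:notation}

\subsection{Rational forms and their poles}

Varieties are irreducible and defined over $\C$. A rational differential form is
attached to the function field, so we denote it by the same letter on every
birational model.

\begin{defn}[Regular and logarithmic forms]\label{def:forms}
  Let $X$ be a normal variety, $P\subset X$ a prime divisor and $\sigma$ a
  rational $p$-form. Let $\ord_P\sigma$ be the smallest order along $P$ of the
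  coefficients of $\sigma$ in a frame of $\Omega^p_X$ at the generic point of
  $P$. We call $\sigma$ \emph{regular along $P$} if $\ord_P\sigma\ge0$, and
  \emph{logarithmic along $P$} if
  $$
  \ord_P\sigma\ge-1\quad\text{and}\quad\ord_Pd\sigma\ge-1.
  $$
  For a reduced divisor $D$, let $\Omega^{[p]}_X(\log D)$ be the sheaf of
  rational $p$-forms that are logarithmic along the components of $D$ and
  regular along all other prime divisors.
\end{defn}

If $X$ is smooth and $D$ has simple normal crossings (snc), this is the usual
locally free sheaf $\Omega^p_X(\log D)$, see \cite[\S2]{EV92}. In general it is
the push-forward of that sheaf from the snc locus, whose complement has
codimension at least two. It is therefore reflexive.

\begin{rem}\label{rem:stable}
  If $\sigma$ is a section of $\Omega^{[p]}_X(\log D)$ and $f$ is a regular
  function, then $d\sigma$ and $df\wedge\sigma$ are sections of
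  $\Omega^{[p+1]}_X(\log D)$. Indeed, $d(d\sigma)=0$ and
  $d(df\wedge\sigma)=-df\wedge d\sigma$.
\end{rem}

\subsection{Pairs and discrepancies}

A \emph{pair} $(Z,\Delta)$ consists of a normal variety and an effective
$\Q$-divisor such that $K_Z+\Delta$ is $\Q$-Cartier. By a \emph{log resolution}
we mean a proper birational morphism $\mu:Y\to Z$ from a smooth variety such
that the exceptional prime divisors and the strict transform of $\supp\Delta$
together form an snc divisor. This includes the log resolutions of \cite{GKK10}.

\begin{defn}[{Discrepancies, cf.~\cite[Sect.~2.3]{KM98}}]
  Let $\mu:Y\to Z$ be a log resolution, and let $K_Y$ and $K_Z$ be the divisors
  of one and the same non-zero rational form of top degree. Write
  \begin{equation}\label{eq:discrep}
    K_Y=\mu^*(K_Z+\Delta)+\sum_Pa(P)\cdot P,
  \end{equation}
  where $P$ runs over all prime divisors of $Y$. The \emph{discrepancies} $a(P)$
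  do not depend on the chosen form. The pair is \emph{log canonical} if
  $a(P)\ge-1$ for all $\mu$ and $P$, and \emph{klt} if $a(P)>-1$ for all $\mu$
  and $P$. The \emph{non-klt locus} is the complement of the largest open set on
  which the pair is klt.
\end{defn}

A prime divisor of $Z$ lies in the non-klt locus exactly when it is a component
of $\rdD$.

\subsection{Reduction to projective resolutions}

Fix the dimension $n$. We will prove the theorem by way of the following
statement.

\begin{lem}\label{lem:reduction}
  Theorem~\ref{thm:main} holds in degree $p$ if the following is true.
  \begin{itemize}
  \item[$(\ast_p)$] Let $(Z,\Delta)$ be a log canonical pair with $Z$ affine of
    dimension $n$, let $\mu:Y\to Z$ be a projective log resolution, and let
    $\sigma\in H^0\bigl(Z,\Omega^{[p]}_Z(\log\rdD)\bigr)$. Then $\sigma$ is
    logarithmic along every prime divisor of $Y$. If the pair is klt, then
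    $\sigma$ is regular on $Y$.
  \end{itemize}
\end{lem}

\begin{proof}
  The two sides of \eqref{eq:main} impose the same conditions along
  non-exceptional prime divisors, so the left side is contained in the right.
  Conversely, let $\sigma$ be a section of the right side over an open set $V$,
  and let $P\subset\pi^{-1}(V)$ be a prime divisor. We have to show that
  $\sigma$ is logarithmic along $P$, and regular along $P$ if
  $\pi(P)\not\subseteq W$.

  Replace $Z$ by an affine open subset of $V$ that meets $\pi(P)$. If
  $\pi(P)\not\subseteq W$, choose this subset disjoint from $W$, so that the
  pair becomes klt. By Chow's lemma and Hironaka's theorem, there is a
  projective log resolution $\mu:Y\to Z$ that factors through $\pi$. The proper
  birational morphism $Y\to\wt Z$ is an isomorphism over the generic point of
  $P$. It remains to apply $(\ast_p)$ to the strict transform of $P$.
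\end{proof}

\subsection{Local integrability}

In one complex variable, $|x|^{2t}$ is integrable near $0$ if and only if
$t>-1$. We also need the following well-known consequence.

\begin{fact}\label{fact:int}
  If $g$ is a non-zero germ of a holomorphic function at $0\in\C^n$, then
  $|g|^{-2s}$ is integrable on a fixed neighborhood of $0$ for all sufficiently
  small $s>0$.
\end{fact}

\begin{proof}
  Assume that $g(0)=0$. By Weierstrass preparation, we may take
  $g=\prod_{j=1}^m(x_1-b_j)$, with roots $b_j$ depending on $x_2,\dots,x_n$.
  Then $|g|^{-2s}\le\sum_j|x_1-b_j|^{-2sm}$. For $sm<1$, the integral of the
  right side over a disc in the variable $x_1$ is bounded independently of the
  $b_j$.
\end{proof}

\section{K\"ahler potentials and a weighted inequality}\label{sec:analysis}

\subsection{Potentials on a resolution}

A projective resolution of an affine variety carries a K\"ahler form with an
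explicit singular potential.

\begin{lem}[Existence of a potential]\label{lem:potential}
  Let $Z\subseteq\C^N$ be a closed subvariety, $\mu:Y\to Z$ a projective
  birational morphism with $Y$ smooth, and $S\subsetneq Y$ a Zariski-closed
  subset. Then there are a K\"ahler form $\omega$ on $Y$, an effective divisor
  $A$ with $S\subseteq\supp A$, and a smooth real function $\varphi$ on
  $U:=Y\setminus\supp A$ such that
  \begin{enumerate}
  \item $i\partial\bar\partial\varphi=\omega$ on $U$, and
  \item if $g$ is a local equation of $A$, then $\varphi-\log|g|^2$ extends
    smoothly across $\supp A$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Embed $Y$ into $Z\times\bP^r\subseteq\C^N\times\bP^r$ over $Z$. As $\mu$ is
  birational, the projection $Y\to\bP^r$ can be written as $[g_0:\dots:g_r]$
  with rational functions $g_j$ on $Z$. After multiplying them by a common
  non-zero factor, we may assume that the $g_j$ are regular on $Z$ and vanish on
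  $\mu(S)\subsetneq Z$.

  Near any point of $Y$ there is an index $k$ for which all quotients $g_j/g_k$
  are regular. The $g_j$ thus generate the ideal of an effective divisor $A$ on
  $Y$, with local equation $g_k$, and $S\subseteq\supp A$. Put
  $$
  \varphi:=\sum_{j=1}^N|z_j|^2+\log\sum_{j=0}^r|g_j|^2.
  $$
  Then $\varphi-\log|g_k|^2=\sum|z_j|^2+\log\sum|g_j/g_k|^2$ is smooth. It is a
  local potential for the restriction $\omega$ to $Y$ of the sum of the
  Euclidean and Fubini--Study forms. Since $\log|g_k|^2$ is pluriharmonic away
  from $\supp A$, both assertions follow.
\end{proof}

\subsection{The weighted inequality}

We first fix the norms.

\begin{notation}
  Let $\omega$ be a K\"ahler form on an $n$-dimensional complex manifold, and
  set $dV:=\omega^n/n!$. The pointwise inner product of two $(q,0)$-forms is
  given by
  \begin{equation}\label{eq:inner}
    \langle\alpha,\beta\rangle\,dV
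    =i^{q^2}\,\alpha\wedge\bar\beta\wedge\frac{\omega^{n-q}}{(n-q)!}.
  \end{equation}
  It is Hermitian and positive definite: if $\omega=i\sum e_j\wedge\bar e_j$ at
  a point, then the forms $e_{j_1}\wedge\dots\wedge e_{j_q}$ with
  $j_1<\dots<j_q$ are orthonormal.
\end{notation}

The next proposition is the heart of the proof. It assumes nothing about the
growth of $\sigma$, and the integrals in it are allowed to be infinite.

\begin{prop}[Weighted inequality]\label{prop:hardy}
  Let $U$ be an $n$-dimensional complex manifold with a K\"ahler form
  $\omega=i\partial\bar\partial\varphi$, where $\varphi:U\to\R$ is smooth. Let
  $\chi:U\to\R$ be a smooth function such that $\supp\chi\cap\{\varphi\ge c\}$
  is compact for every $c\in\R$. Let $\sigma$ be a holomorphic $p$-form on $U$
  with $p<n$, and set
  $$
  \eta:=\chi\,d\sigma+2\,\partial\chi\wedge\sigma.
  $$
  Then every smooth function $v:\R\to\R$ with $v>0$ and $v'>0$ satisfies
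  \begin{equation}\label{eq:hardy}
    (n-p)\int_U\chi^2\,v(\varphi)\,|\sigma|^2\,dV
    \le\frac14\int_U\frac{v(\varphi)^2}{v'(\varphi)}\,|\eta|^2\,dV.
  \end{equation}
\end{prop}

\begin{proof}
  Given a smooth function $w$ with compact support in $U$, consider
  $$
  \Theta:=i^{(p+1)^2}\,w\sigma\wedge\overline{\partial\varphi\wedge\sigma}
  \wedge\frac{\omega^{n-p-1}}{(n-p-1)!}.
  $$
  This form has type $(n-1,n)$, so $d\Theta=\partial\Theta$. We have
  $\partial\omega=0$, and $\partial\bar\sigma=0$ because $\sigma$ is
  holomorphic. Hence
  $\partial\bigl(\overline{\partial\varphi\wedge\sigma}\bigr)
  =\partial\bar\partial\varphi\wedge\bar\sigma=-i\,\omega\wedge\bar\sigma$.
  Since $i^{(p+1)^2}(-1)^p(-i)=i^{p^2}$, the Leibniz rule and \eqref{eq:inner}
  give
  $$
  d\Theta=\Bigl(\bigl\langle\partial(w\sigma),\,\partial\varphi\wedge\sigma
  \bigr\rangle+(n-p)\,w\,|\sigma|^2\Bigr)\,dV.
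  $$
  By Stokes' theorem,
  \begin{equation}\label{eq:stokes}
    (n-p)\int_Uw\,|\sigma|^2\,dV
    =-\int_U\bigl\langle\partial(w\sigma),\,\partial\varphi\wedge\sigma
    \bigr\rangle\,dV.
  \end{equation}

  Fix a smooth non-decreasing function $\rho:\R\to[0,1]$ that equals $0$ on
  $(-\infty,0]$ and $1$ on $[1,\infty)$. For $k\in\mathbb N$, put
  $\rho_k(t):=\rho(t+k)$ and $u:=\rho_kv$. Note that $u'\ge\rho_kv'$. The
  function $w:=\chi^2u(\varphi)$ has compact support, by the assumption on
  $\chi$. From now on, functions of one variable are understood to be evaluated
  at $\varphi$. We have
  $$
  \partial(w\sigma)=\chi u\,\eta+\chi^2u'\,\partial\varphi\wedge\sigma.
  $$
  With $\theta:=\chi\,\partial\varphi\wedge\sigma$, Equation~\eqref{eq:stokes}
  therefore yields
  \begin{align*}
    (n-p)\int_U\chi^2\rho_kv\,|\sigma|^2\,dV
    &=-\int_U\bigl(u\,\langle\eta,\theta\rangle+u'\,|\theta|^2\bigr)\,dV\\
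    &\le\int_U\rho_k\bigl(v\,|\eta|\,|\theta|-v'\,|\theta|^2\bigr)\,dV\\
    &\le\frac14\int_U\frac{v^2}{v'}\,|\eta|^2\,dV.
  \end{align*}
  The last step uses $0\le\rho_k\le1$ and the inequality $bt-ct^2\le b^2/(4c)$,
  valid for $c>0$. Letting $k\to\infty$, we obtain \eqref{eq:hardy} by monotone
  convergence.
\end{proof}

\part{THE EXTENSION THEOREM}

\section{Proof of Theorem~\ref*{thm:main} for $n$-forms}\label{sec:top}

The induction starts in top degree. This is the only place where the bounds on
the discrepancies are used.

\begin{prop}\label{prop:top}
  Statement $(\ast_n)$ of Lemma~\ref{lem:reduction} is true.
\end{prop}

\begin{proof}
  We may assume that $\sigma\ne0$, and take its divisors on $Z$ and $Y$ as $K_Z$
  and $K_Y$. By assumption, $K_Z+\rdD$ is effective. So is the $\Q$-Cartier
  divisor $K_Z+\Delta$, and hence its pull-back to $Y$. For every prime divisor
  $P\subset Y$, Equation~\eqref{eq:discrep} now gives
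  $$
  \ord_P\sigma\ge a(P)\ge-1.
  $$
  As $d\sigma=0$, the form $\sigma$ is logarithmic along $P$. If the pair is
  klt, then $\ord_P\sigma$ is an integer greater than $-1$, and $\sigma$ is
  regular along $P$.
\end{proof}

\section{Proof of Theorem~\ref*{thm:main} for forms of lower degree}
\label{sec:lower}

The inductive step rests on the following proposition, in which the
singularities of $Z$ are arbitrary.

\begin{prop}[Lowering the degree]\label{prop:step}
  Let $Z\subseteq\C^N$ be a closed subvariety of dimension $n$, and $\mu:Y\to Z$
  a projective birational morphism with $Y$ smooth. Let $\sigma$ be a rational
  $p$-form with $p<n$, and consider the $(p+1)$-forms
  \begin{equation}\label{eq:test}
    d\sigma,\quad dz_1\wedge\sigma,\quad\dots,\quad dz_N\wedge\sigma.
  \end{equation}
  \begin{enumerate}
  \item[(a)] If there is a reduced snc divisor $D\subset Y$ such that these
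    forms are regular on $Y\setminus D$ and have at most simple poles along $D$,
    then $\sigma$ is logarithmic along every prime divisor of $Y$.
  \item[(b)] If these forms are regular on $Y$, then so is $\sigma$.
  \end{enumerate}
\end{prop}

Both parts are applications of Proposition~\ref{prop:hardy}. They share their
setup and differ in the choice of the weight $v$.

\subsection{Proof of Proposition~\ref*{prop:step}: Setup}

In case (b), put $D:=\emptyset$. Let $S$ be the union of $D$ and the polar set
of $\sigma$ on $Y$, and take $\omega$, $A$, $U$ and $\varphi$ from
Lemma~\ref{lem:potential}. Then $\sigma$ is holomorphic on $U$. Norms and
volumes refer to $\omega$. Since $\omega$ is a K\"ahler form on all of $Y$, they
are comparable to the Euclidean ones in coordinates near any point of $Y$.

Suppose that $\sigma$ has a pole of order $m\ge1$ along a prime divisor
$P\subset Y$, and let $a\ge1$ be the multiplicity of $P$ in $A$. Choose a
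general point $y\in P$, and local coordinates centered at $y$ with
$P=\{x_1=0\}$. Near $y$ we have
\begin{equation}\label{eq:size}
  |\sigma|^2\asymp|x_1|^{-2m}\quad\text{and}\quad
  e^{\varphi}\asymp|x_1|^{2a},
\end{equation}
where $\asymp$ means that the ratio lies between two positive constants.

Let $\chi_0:\C^N\to\R$ be smooth, compactly supported and equal to $1$ near
$\mu(y)$, and set $\chi:=\chi_0\circ\mu$. The support $K\subseteq Y$ of $\chi$
is compact, because $Y\to\C^N$ is proper. The function $e^\varphi$ extends
continuously to $Y$, with zero set $\supp A$. Each set $K\cap\{\varphi\ge c\}$
is thus a compact subset of $U$, and Proposition~\ref{prop:hardy} applies. By
the chain rule, the form $\eta$ occurring there is
\begin{equation}\label{eq:eta}
  \eta=\chi\,d\sigma+2\sum_{j=1}^N
  \Bigl(\frac{\partial\chi_0}{\partial z_j}\circ\mu\Bigr)\,dz_j\wedge\sigma.
\end{equation}
It is a linear combination of the forms \eqref{eq:test}, with coefficients that
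are smooth on $Y$ and supported in $K$.

\subsection{Proof of Proposition~\ref*{prop:step}: The logarithmic case}

Assume the hypothesis of (a). For any $s>0$, take $v(t):=e^{st}$, so that
$v^2/v'=e^{st}/s$. Near a point of $K$, choose coordinates $\xi_1,\dots,\xi_n$
in which $D$ is defined by $\xi_1\cdots\xi_l$, with $l\ge0$. This product
divides a local equation of $A$. Together with \eqref{eq:eta}, this shows that
$$
e^{s\varphi}\,|\eta|^2\le C\,|\xi_1\cdots\xi_l|^{2s-2}
$$
near the point, for some constant $C$. The right side is locally integrable and
$K$ is compact, so the right side of \eqref{eq:hardy} is finite. Consequently,
$e^{s\varphi}|\sigma|^2$ is integrable near $y$. By \eqref{eq:size}, this means
that $sa-m>-1$. As $s>0$ was arbitrary, $m\le1$.

All poles of $\sigma$ on $Y$ are therefore simple. The same holds for $d\sigma$
by hypothesis, and (a) follows.

\subsection{Proof of Proposition~\ref*{prop:step}: The regular case}

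Assume the hypothesis of (b). By \eqref{eq:eta}, the function $|\eta|$ is
bounded and vanishes outside $K$. This time take $v(t):=1+e^{st}$, so that
$$
\frac{v(\varphi)^2}{v'(\varphi)}
=\frac1s\bigl(e^{-s\varphi}+2+e^{s\varphi}\bigr).
$$
Locally on $Y$ we have $e^\varphi\asymp|g|^2$, where $g$ is an equation of $A$.
Hence $e^{s\varphi}$ is bounded on $K$, and Fact~\ref{fact:int} allows us to
choose $s>0$ such that $e^{-s\varphi}$ is integrable over $K$. The right side of
\eqref{eq:hardy} is then finite. Since $v\ge1$, it follows that $|\sigma|^2$ is
integrable near $y$. This contradicts \eqref{eq:size}, because $m\ge1$. So
$\sigma$ has no poles, and Proposition~\ref{prop:step} is proved. \qed

\subsection{Proof of Theorem~\ref*{thm:main}: End of proof}

By Lemma~\ref{lem:reduction} and Proposition~\ref{prop:top}, it suffices to show
that $(\ast_{p+1})$ implies $(\ast_p)$ for $0\le p<n$. Let $(Z,\Delta)$,
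$\mu:Y\to Z$ and $\sigma$ be as in $(\ast_p)$, and choose a closed embedding
$Z\subseteq\C^N$. Let $D\subset Y$ be the snc divisor formed by the exceptional
prime divisors and the strict transform of $\supp\Delta$.

By Remark~\ref{rem:stable}, the forms \eqref{eq:test} are global sections of
$\Omega^{[p+1]}_Z(\log\rdD)$. In particular, they are regular along every prime
divisor of $Y$ that is not contained in $D$. By $(\ast_{p+1})$, they have at
most simple poles along $D$, and no poles at all if the pair is klt. Parts (a)
and (b) of Proposition~\ref{prop:step} now give the two assertions of
$(\ast_p)$. \qed

\begin{rem}
  Repeated use of Proposition~\ref{prop:step}(b) shows that a rational $p$-form
  $\sigma$ is regular on $Y$ as soon as all $n$-forms
  $$
  dz_{j_1}\wedge\dots\wedge dz_{j_{n-p}}\wedge\sigma\quad\text{and}\quad
  dz_{j_1}\wedge\dots\wedge dz_{j_{n-p-1}}\wedge d\sigma
  $$
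  are regular on $Y$. Indeed, this condition passes from $\sigma$ to each of the
  forms \eqref{eq:test}. We thus recover the criterion \cite[Thm.~1.1]{KS21} for
  algebraic forms.
\end{rem}

\end{document}
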